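# Hilbert's tenth problem over the p-adic integers is in PSPACE

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that solvability of a system of polynomial equations over $\mathbb Z_p$ can be decided in polynomial space, with $p$ part of the input. We first prove a singly exponential bound in Greenberg's approximation theorem, where the previous bounds were doubly exponential. We then give a polynomial-space algorithm for polynomial congruences modulo $p^N$ with $N$ written in binary.

## 1. Introduction

The complexity of *linear* equations with $p$-adic valuation constraints is well understood. Guépin, Haase and Worrell [GHW] placed the problem in NP, and Bodirsky and Fehm [BF] determined its tractable cases. The motivation given in [BF] is the general problem of solving *polynomial* equations. We treat that problem over $\mathbb Z_p$.

Throughout, $v=v_p$, and the valuation of a tuple is the minimum of the valuations of its entries. An integer polynomial has *size $(d,\tau)$* if its degree is at most $d$ and its coefficients have absolute value at most $2^\tau$. We consider systems $f=(f_1,\dots,f_s)$ of polynomials of size $(d,\tau)$ in $x=(x_1,\dots,x_n)$, where $n,d\ge2$ and $\tau\ge1$.

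### Previous results

Nerode [Ner] proved that solvability over $\mathbb Z_p$ is decidable. Greenberg [Gr] showed that approximate solutions lie close to exact ones. Birch and McCann [BM] gave an effective $N$ such that solvability modulo $p^N$ implies solvability in $\mathbb Z_p$. The best bound I know is due to Chistov and Karpinski [CK] (see also Chistov [Ch]):
$$N\le \tau\, d^{\,2^{n(1+o(1))}}.$$
Searching modulo this $p^N$ takes doubly exponential space, as does Egidi's procedure for the full theory of $\mathbb Q_p$ [Eg]. I know of no earlier algorithm for the general problem that runs in singly exponential time, even nondeterministically. Even for one variable with exponents in binary, the general bound recorded in [AIRR] is EXPTIME.

Over $\mathbb R$, by contrast, the problem has been known to be in PSPACE since Canny's work [Ca1], and it was recently placed in the counting hierarchy [Me, OA]. The gap between the real and $p$-adic cases is discussed in [AIRR, §1.1].

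### New results

**Theorem A.** *Given $f$ and a prime $p$, one can decide whether $f$ has a zero in $\mathbb Z_p^n$ using work space polynomial in $n+\log(sd\tau p)$. The problem is in PSPACE, with $p$ in binary, even when the $f_i$ are given by arithmetic circuits.*

This follows from two independent theorems.

**Theorem B.** *There is an absolute constant $C$ with the following property. Let $p$ be a prime, let $\nu\ge0$, and let $a\in\mathbb Z_p^n$ satisfy*
$$v(f(a))\ge d^{\,n^C}(\nu+\tau).$$
*Then there is $b\in\mathbb Z_p^n$ with $f(b)=0$ and $v(b-a)\ge\nu$.*

Exponential growth is unavoidable. The system $x_1=2^\tau$, $x_{i+1}=x_i^d$ for $i<n$, $x_n^d=0$ is solvable modulo $2^{\tau d^n}$ but not in $\mathbb Z_2$.

**Theorem C.** *Given $f$, a prime $p$ and $N\ge1$, one can decide whether $f(x)\equiv0\pmod{p^N}$ is solvable, and output a solution if it is, using work space polynomial in $n+\log(sd\tau pN)$.*

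A solution has $nN$ digits in base $p$, so the algorithm of Theorem C cannot store one.

*Proof of Theorem A.* Apply Theorem C with $N=d^{n^C}\tau$, and Theorem B with $\nu=0$. For circuits, first introduce one variable and one equation of degree at most two per gate. ∎

Taking $\nu>0$ yields the first $\nu$ digits of an exact solution, in space polynomial in the input length and $\log\nu$.

**Corollary D.** *The following problems are in PSPACE, with $p$ part of the input.*

1. *Deciding whether a projective variety over $\mathbb Q$, possibly singular, has a $\mathbb Q_p$-point.*
2. *Deciding satisfiability over $\mathbb Z_p$ of positive Boolean combinations of conditions $g=0$, $v(g)\le v(h)$ and $v(g)\bowtie c$. Here $g,h$ are integer polynomials, $\bowtie$ is one of $\le,\ge,=,\ne$, and $c\in\mathbb N$ is in binary.*

*Proof.* A projective point has integral coordinates of which one equals $1$. This gives (1). For (2), $v(g)\le v(h)$ means $\exists z\,(h=gz)$, and $p^c$ has a small circuit. Write $\ne$ as a disjunction and enumerate the choices of disjuncts. ∎

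### The two ideas

The usual proof of Greenberg's theorem passes repeatedly to the singular locus, raising the degrees to a power each time. In Section 2, Nadel vanishing lets us instead multiply the degrees by only $n^2$ at each step.

For Theorem C, we move a solution along an analytic arc until one Taylor coefficient of the arc takes a value with a short description. This removes one degree of freedom. Hensel's lemma bounds the order of that coefficient by the working *precision*, independently of all degrees, and the precision grows only by a factor of $8$ per step. After $n$ steps the solution is an isolated algebraic point, specified by polynomially many bits. The use of derivatives to locate $p$-adic points goes back to Cohen [Co].

## 2. Proof of Theorem B

We write $t^*$ for a quantity bounded by $t^{n^{O(1)}}$, with an absolute implied constant. A product of $n$ such quantities with a common constant is again $t^*$.

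Varieties are closed subsets of $\mathbb A^n_{\mathbb Q}$, and components are taken over $\mathbb Q$ unless stated otherwise. The degree of a variety is the sum of the degrees of all its geometric components. We write $Z(\mathcal F)$ for a zero set, and $I(W)_{\le t}$ for the space of rational polynomials of degree at most $t$ vanishing on $W$.

### 2.1 Quoted results

Let $\mathcal F$ be a set of polynomials of size $(t,\tau)$, with $t\ge2$. In what follows one may assume $|\mathcal F|\le(t+1)^n$, by passing to a linearly independent subset.

**(F1) Bézout** [He]. We have $\deg(X\cap Y)\le\deg X\deg Y$ and $\deg Z(\mathcal F)\le t^n$. Every variety $X$ is the zero set of polynomials of degree at most $\deg X$.

**(F2) Arithmetic Bézout** [KPS, §2]. Every isolated point of $Z(\mathcal F)(\overline{\mathbb Q})$ has absolute logarithmic Weil height at most $\tau t^*$.

**(F3) Arithmetic Nullstellensatz** [KPS, Theorem 1]. If $Z(\mathcal F)=\emptyset$, then $c=\sum_{h\in\mathcal F}q_hh$ for a nonzero integer $c$ with $\log|c|\le\tau t^*$ and integer polynomials $q_h$ of degree at most $4nt^n$.

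Suppose $g$ has size $(t,\tau)$ and vanishes on $Z(\mathcal F)$. Apply (F3) to $\mathcal F\cup\{1-x_0g\}$ and substitute $x_0=1/g$. This gives $cg^m\in\mathcal F\,\mathbb Z[x]$ with $m\le t^*$. Hence
$$v(\mathcal F(a))\le t^*\big(v(g(a))+\tau\big)\qquad\text{for all }a\in\mathbb Z_p^n.\tag{1}$$

**(F4) Nadel vanishing** [La, §9.4]. Let $\mathfrak a\ne0$ be an ideal sheaf on $\mathbb P^n$ generated by forms of degree $t$, and let $\lambda>0$ be rational. Its multiplier ideal satisfies $H^i(\mathbb P^n,\mathcal J(\mathfrak a^\lambda)(m))=0$ whenever $i>0$ and $m+n+1>\lambda t$. The statement over $\mathbb Q$ follows from the one over $\mathbb C$ by base change.

### 2.2 Equations for a component

**Lemma 2.1.** *Let $W$ be a component of $Z(\mathcal F)$, where $\mathcal F$ has size $(t,\tau)$. Then $I(W)_{\le t}$ has a basis of integer polynomials of size $(t,\tau t^*)$.*

*Proof.* Let $g\in\overline{\mathbb Q}[x]$ have degree at most $t$ and not vanish on $W$. We first find a point of $W$ of height at most $\tau t^*$ at which $g\ne0$.

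Work over $\overline{\mathbb Q}$. Start with $Z=Z(\mathcal F)$, with $P=g$, and with a geometric component $U\subseteq W$ on which $P$ does not vanish. Repeat the following step while $\dim U>0$.

Using (F1), multiply $P$ by a polynomial of degree at most $t^n$ that vanishes on the other components of $Z$ but not on $U$. Choose a coordinate $x_i$ that is nonconstant on $U$. A general linear section of $U$ contains an irreducible curve of degree at most $t^n$ on which $x_i$ is nonconstant and $P$ does not vanish identically. This curve has at most $t^n$ branches at infinity and at most $t^n\deg P$ zeros of $P$. So $x_i$ takes some integer value $c\in[0,\,t^n(1+\deg P)]$ at a point of the curve where $P\neq0$.

Replace $Z$ by $Z\cap\{x_i=c\}$, and $U$ by a component of the new $Z$ on which $P$ does not vanish. By the choice of $P$, the new $U$ is properly contained in the old one.

After at most $n$ steps, $U$ is an isolated point of a system of size $(t,\tau t^*)$. It has the required height by (F2).

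Consequently $I(W)_{\le t}\otimes\overline{\mathbb Q}$ is the kernel of at most $(t+1)^n$ independent evaluation functionals, at points of height at most $\tau t^*$. The vector of maximal minors of their matrix has projective height at most $\tau t^*$. Up to signs and scaling, it is the Plücker vector of the rational space $I(W)_{\le t}$. Scale it to a primitive integer vector. Cramer's rule then gives a basis whose nonzero coefficients are, up to sign, entries of this vector. ∎

The next lemma is a standard type of application of multiplier ideals, in the manner of Ein and Lazarsfeld. Related interpolation bounds are due to Chardin and Philippon [CP].

**Lemma 2.2.** *Let $W$ be a component of $Z(\mathcal F)$ of codimension $c\ge1$, where $\mathcal F$ has size $(t,\tau)$. Then there are $g_1,\dots,g_c\in I(W)$ of size $(nt,\tau t^*)$ whose Jacobian matrix has a $c\times c$ minor not vanishing identically on $W$.*

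*Proof.* Let $\mathfrak a$ be the ideal sheaf on $\mathbb P^n$ generated by the degree-$t$ homogenizations of $\mathcal F$. Let $\eta$ be the generic point of $W$. Take a log resolution $\mu:Y\to\mathbb P^n$ of $\mathfrak a$, defined over $\mathbb Q$, that dominates the blow-up of $\overline W$. Write
$$\mathfrak a\mathcal O_Y=\mathcal O_Y\Big(-\sum r_EE\Big),\qquad K_{Y/\mathbb P^n}=\sum k_EE.$$
Let $\lambda$ be the minimum of $(k_E+1)/r_E$ over the prime divisors $E$ with $\mu(E)=\overline W$. The divisor coming from the blow-up has $k_E=c-1$, so $\lambda\le c\le n$. Put
$$\mathcal J=\mathcal J(\mathfrak a^\lambda)=\mu_*\mathcal O_Y\Big(\sum(k_E-\lfloor\lambda r_E\rfloor)E\Big).$$

A germ $g$ at $\eta$ lies in $\mathcal J_\eta$ exactly when $\operatorname{ord}_Eg\ge\lfloor\lambda r_E\rfloor-k_E$ for every $E$ with $\eta\in\mu(E)$. If $\mu(E)=\overline W$, the right side is at most $1$, with equality for some $E$. If $\mu(E)$ is larger, then $r_E=0$ because $W$ is a component, and the condition is empty. Hence $\mathcal J_\eta=\mathfrak m_\eta$.

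By (F4), $H^i(\mathcal J(nt-i))=0$ for $1\le i\le n$. By Castelnuovo–Mumford regularity [La, §1.8], $\mathcal J(nt)$ is globally generated. So $I(W)_{\le nt}$ generates $\mathfrak m_\eta$, and its Jacobian matrix has rank $c$ at $\eta$. Choose the $g_i$ from the basis given by Lemma 2.1, applied with $nt$ in place of $t$. ∎

### 2.3 Smooth charts

Let $V=Z(f)$. We may assume $V\ne\mathbb A^n$. The bounds in the next proposition do not depend on $X$.

**Proposition 2.3.** *For every irreducible variety $X\subseteq V$ there are integer polynomials $g=(g_1,\dots,g_c)$ and $h$, of size $(d^*,\tau d^*)$, such that:*

1. *$g$ vanishes on $X$, and $h$ does not vanish identically on $X$;*
2. *$h$ is divisible in $\mathbb Z[x]$ by a $c\times c$ Jacobian minor $J$ of $g$;*
3. *$Z(g)\setminus Z(h)\subseteq V$.*

*Proof.* We construct sets $\mathcal G_0\subseteq\mathcal G_1\subseteq\cdots$ of polynomials vanishing on $X$, starting with $\mathcal G_0=\{f_1,\dots,f_s\}$.

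For each component $W\supseteq X$ of $Z(\mathcal G_j)$, Lemma 2.2 gives a tuple $g^W$ and a minor $J_W$. If some $J_W$ does not vanish identically on $X$, stop. Otherwise add all these $J_W$ to $\mathcal G_j$ to obtain $\mathcal G_{j+1}$.

Each step lowers the largest dimension of a component containing $X$, so we stop at some $j<n$. Each step multiplies the degree bound by at most $n^2$, so all degrees are at most $n^{2n}d=d^*$. Each step therefore multiplies the bound on the coefficient length by $d^*$. All the polynomials thus have size $(d^*,\tau d^*)$.

Let $W$, $g=g^W$ and $J=J_W$ be the data at which we stop. Where $J\ne0$, the set $Z(g)$ is smooth of dimension $\dim W$. Hence $W$ is a component of $Z(g)$, and it is the only one containing $X$.

There are at most $d^*$ other components. By (F1) and Lemma 2.1, each has an equation of size $(d^*,\tau d^*)$ that does not vanish identically on $X$. Let $h$ be $J$ times the product of these equations. Then $Z(g)\setminus Z(h)\subseteq W\subseteq V$. ∎

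### 2.4 The descent

Fix $a\in\mathbb Z_p^n$ and $\nu\ge0$, and suppose $f$ has no zero $b\in\mathbb Z_p^n$ with $v(b-a)\ge\nu$. It suffices to show that $v(f(a))\le d^*(\nu+\tau)$.

Let $D=d^*$ be the degree bound in Proposition 2.3, and put $B=d^nD^n$. We construct sets $\mathcal F_j$ of size $(B,\tau_j)$ such that $V_j=Z(\mathcal F_j)$ satisfies
$$V_j\subseteq V,\qquad \dim V_j<n-j,\qquad \deg V_j\le d^nD^j.$$
Start with $\mathcal F_0=\{f_1,\dots,f_s\}$ and $\tau_0=\tau$. Write $\omega_j=v(\mathcal F_j(a))$.

Suppose $V_j\ne\emptyset$. For each component $X$ of $V_j$, let $\mathcal E_X$ be the basis of $I(X)_{\le B}$ from Lemma 2.1. By (F1), $Z(\mathcal E_X)=X$. Choose from each $\mathcal E_X$ an element of least valuation at $a$. The product of these at most $B$ elements vanishes on $V_j$. So by (1), some component $X$ satisfies
$$\omega_j\le B^*\big(v(\mathcal E_X(a))+\tau_j\big).\tag{2}$$

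Take $g,h,J$ for this $X$ from Proposition 2.3. We claim that
$$v(g(a))\le2v(h(a))+\nu.\tag{3}$$
Otherwise $v(g(a))>2v(J(a))$. Hensel's lemma then gives $b\in\mathbb Z_p^n$ with $g(b)=0$ and
$$v(b-a)\ge v(g(a))-v(J(a))>v(h(a))+\nu.$$
Thus $h(b)\ne0$, so $f(b)=0$, contrary to our assumption.

Since $g$ vanishes on $Z(\mathcal E_X)$, inequalities (1) and (3) give
$$v(\mathcal E_X(a))\le B^*\big(v(h(a))+\nu+\tau_j\big).\tag{4}$$

Put $\mathcal F_{j+1}=\mathcal E_X\cup\{h\}$. It has the required properties, with $\tau_{j+1}=B^*\tau_j$. Moreover $\omega_{j+1}$ is the smaller of $v(\mathcal E_X(a))$ and $v(h(a))$. In either case, (2) and (4) imply
$$\omega_j\le B^*(\omega_{j+1}+\nu+\tau_j).$$

For some $j\le n$ we reach $V_j=\emptyset$, and then $\omega_j\le B^*\tau_j$ by (F3). The implied constants do not depend on $j$. Hence $\omega_0\le B^*(\nu+\tau)=d^*(\nu+\tau)$. This proves Theorem B. ∎

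## 3. Solutions with short descriptions

Fix $f$, $p$ and $N$, and put $S=n+\log(sd\tau pN)$. Call a number *moderate* if it is at most $2^{S^{O(1)}}$.

### 3.1 Systems and their points

Let $0\le r\le n$. A *system of level $r$* consists of:

- a tuple $y$ of $M$ variables, which includes $x_{r+1},\dots,x_n$;
- a tuple $F$ of $M$ integer polynomials of degree at most $2$ in $x_1,\dots,x_r,y$;
- polynomials $Q\ne0$ and $g_{r+1},\dots,g_n$ in $\mathbb Z[x]$;
- a tuple $\phi\in(Q^{-1}\mathbb Z[x])^M$, indexed by the variables $y$, whose entry for $x_i$ is $x_i$.

We require
$$F(x_{\le r},\phi)\equiv0\pmod{(g_{r+1},\dots,g_n)}\quad\text{in }\mathbb Q[x,1/Q].\tag{5}$$

The equations $F$ will control the $p$-adic precision. The data $(Q,g,\phi)$ describe the same points using only $n$ variables, and will control the degrees.

Write $F_y$ for the $M\times M$ Jacobian matrix with respect to $y$. Put $J=\det(\partial g_i/\partial x_j)_{i,j>r}$, with $J=1$ if $r=n$. For an integer $E\ge1$, an *$E$-point* of the system is a point $a\in\mathbb Z_p^n$ such that:

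- **(P1)** $g(a)=0$ and $Q(a)J(a)\ne0$;
- **(P2)** $b=\phi(a)$ lies in $\mathbb Z_p^M$;
- **(P3)** $F_y(a_{\le r},b)$ is invertible, and $p^EF_y(a_{\le r},b)^{-1}$ has entries in $\mathbb Z_p$.

By (5), such a point satisfies $F(a_{\le r},b)=0$.

**The initial system** has level $n$. It has a variable $y_\alpha$ for each monomial $x^\alpha$ of degree at most $d$, and variables $q_1,\dots,q_s$. Writing $f_j=\sum_\alpha f_{j,\alpha}x^\alpha$, its equations are
$$y_0=1,\qquad y_\alpha=x_iy_{\alpha-\mathbf e_i},\qquad p^Nq_j=\sum_\alpha f_{j,\alpha}y_\alpha.$$
Here, for each $\alpha\ne0$, we use the least $i$ with $\alpha_i>0$. Take $Q=p^N$ and $\phi=(x^\alpha,\,f_j/p^N)$.

The matrix $F_y$ is block triangular, with one unipotent diagonal block and one diagonal block $p^NI$. So the $N$-points of the initial system are exactly the $a\in\mathbb Z_p^n$ with $f(a)\equiv0\pmod{p^N}$.

### 3.2 Successors

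Suppose we are given a system of level $r\ge1$ and an integer $E\ge1$. A *label* is a tuple $(e,k,\ell,\theta,m,u)$, where $e,m,u\ge0$, $k\ge1$ and $1\le\ell\le M$ are integers, and $\theta$ is one of the new variables listed next. A label determines a *successor* of level $r-1$, whose data we mark with $+$.

The variables $y^+$ are $x_r$ and the entries of $M$-tuples $Y_0=y,Y_1,\dots,Y_{k-1}$ and $W_0,\dots,W_{k-1}$. Put $Y(T)=\sum Y_jT^j$ and $W(T)=\sum W_jT^j$. The equations $F^+$ are
$$F(x_{<r},\,x_r+p^eT,\,Y(T))\equiv0\pmod{T^k},\tag{6}$$
$$F_y(x_{<r},\,x_r+p^eT,\,Y(T))\,W(T)\equiv p^E\mathbf e_\ell\pmod{T^k},\tag{7}$$
$$\theta=up^m.\tag{8}$$
Taken coefficientwise, these are $M^+=2kM+1$ equations of degree at most $2$. They include the old equations $F=0$.

To define the remaining data, put
$$P=Q\,J\,\det\big(Q\,F_y(x_{\le r},\phi)\big)\in\mathbb Z[x].$$
If $P=0$, the system has no $E$-point, and we define no successor. Otherwise let $\psi=p^EF_y(x_{\le r},\phi)^{-1}\mathbf e_\ell$. Let $\xi$ be the unique derivation of $\mathbb Q[x,1/P]$ with
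$$\xi x_i=0\ \ (i<r),\qquad \xi x_r=1,\qquad \xi g_i=0\ \ (i>r).$$
By Cramer's rule, $P\phi$, $P\psi$ and the coefficients of $P\xi$ are integer polynomials. For $U\in\mathbb Z[x]$ we have
$$\xi(U/P^i)=\big(P\cdot(P\xi)U-iU\cdot(P\xi)P\big)/P^{i+2}.\tag{9}$$

Define $\phi^+$ by assigning
$$x_r\mapsto x_r,\qquad Y_j\mapsto p^{ej}\xi^j\phi/j!,\qquad W_j\mapsto p^{ej}\xi^j\psi/j!.$$
By (9), $Q^+=k!\,P^{2k}$ is a common denominator. Keep $g_{r+1},\dots,g_n$ and add
$$g_r=Q^+\cdot(\phi^+_\theta-up^m).$$

Condition (5) holds for the successor. Indeed, $\exp(p^eT\xi)$ is a ring homomorphism $\mathbb Q[x,1/P]\to\mathbb Q[x,1/P][[T]]$. It fixes $x_{<r}$ and $g_{r+1},\dots,g_n$, and sends $x_r$ to $x_r+p^eT$. Applying it to (5) and to $F_y(x_{\le r},\phi)\psi=p^E\mathbf e_\ell$ handles (6) and (7). Equation (8) is handled by $g_r$.

### 3.3 Some successor has a point

We need Hensel's lemma over $\mathcal O=\mathbb Z_p[[T]]$.

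**Lemma 3.1.** *Let $\Phi\in\mathcal O[y]^M$, $\bar y\in\mathcal O^M$ and $\bar w\in\mathcal O^{M\times M}$ satisfy*
$$\Phi(\bar y)\equiv0,\qquad \Phi_y(\bar y)\bar w\equiv p^EI\pmod{p^{2E+1}T}.$$
*Then $\Phi$ has a zero $y\in\mathcal O^M$ such that $y(0)=\bar y(0)$ and $p^E\Phi_y(y)^{-1}\in\mathcal O^{M\times M}$.*

*Proof.* Substitute $y=\bar y+p^{E+1}T\bar wz$. Taylor expansion gives
$$\Phi(y)=p^{2E+1}T\,\big(c+z+T\Psi(z)\big)$$
with $c\in\mathcal O^M$ and $\Psi\in\mathcal O[z]^M$. The last factor has a zero in $\mathcal O^M$, by $T$-adic iteration. For this zero, $\Phi_y(y)\bar w\equiv p^EI\pmod{p^{E+1}T}$. So $\Phi_y(y)\bar w$ is $p^E$ times an invertible matrix over $\mathcal O$. ∎

**Proposition 3.2.** *Suppose a system of level $r\ge1$ has an $E$-point. Let $\delta\ge1$ bound the degrees of $P$ and the $g_i$. Then some successor whose label satisfies*
$$e\le2E+1,\qquad k<4E,\qquad m<4E,\qquad u<16p^5E^2(\delta^{n+1}+1)$$
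*has an $8E$-point.*

*Proof.* Let $a$ be the $E$-point and let $b=\phi(a)$. Note that $P(a)\neq0$.

**Step 1: an integral arc.** Let $y(T)\in\mathbb Q_p[[T]]^M$ be the unique solution of
$$F(a_{<r},\,a_r+T,\,y(T))=0,\qquad y(0)=b.$$
Put $w(T)=p^EF_y(a_{<r},a_r+T,y(T))^{-1}$. Let $e\ge0$ be the least integer for which
$$\hat y(T)=y(p^eT)\quad\text{and}\quad\hat w(T)=w(p^eT)$$
have entries in $\mathcal O$. Lemma 3.1, applied to $F(a_{<r},a_r+p^{2E+1}T,y)$ with the constants $\bar y=b$ and $\bar w=w(0)$, shows that $e$ exists and $e\le2E+1$.

**Step 2: a large coefficient of low order.** Consider the series $a_r+p^eT$ and the entries of $\hat y$ and $\hat w$. We claim that one of them, $H=\sum H_jT^j$, satisfies
$$v(H_i)<2i\quad\text{for some }1\le i\le2E.\tag{10}$$

If $e\le1$, take $H=a_r+p^eT$ and $i=1$. Suppose that $e\ge2$ and the claim fails. Then the truncations $\tilde y,\tilde w$ of $y(p^{e-2}T),w(p^{e-2}T)$ modulo $T^{2E+1}$ have coefficients in $\mathbb Z_p$. Hence the entries of
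$$F(a_{<r},a_r+p^{e-2}T,\tilde y)\quad\text{and}\quad F_y(a_{<r},a_r+p^{e-2}T,\tilde y)\,\tilde w-p^EI$$
lie in $T^{2E+1}\mathcal O$.

Replace $T$ by $pT$. The hypotheses of Lemma 3.1 now hold for $F(a_{<r},a_r+p^{e-1}T,y)$. By uniqueness of the formal solution, $y(p^{e-1}T)$ and $w(p^{e-1}T)$ are integral. This contradicts the minimality of $e$.

**Step 3: a coefficient that can be prescribed.** Choose $k\ge0$ minimizing $v(H_k)+2|k-i|$, and put $A=v(H_k)\ge0$. By (10), $A+2|k-i|<2i$. Hence $1\le k<4E$ and $A<4E$. Minimality and the triangle inequality give
$$v(H_j)\ge A-2|j-k|\qquad\text{for all }j\ge0.\tag{11}$$

For $z\in p\mathbb Z_p$, let $G(z)$ be the coefficient of $T^{k-1}$ in $H(z+T)$:
$$G(z)=H_{k-1}+kH_kz+\sum_{j\ge2}\binom{k-1+j}{j}H_{k-1+j}z^j.$$
Put $\kappa=v(k)$ and $\mathcal D=p^{\kappa+3}\mathbb Z_p$. Substitute $z=p^{\kappa+3}z_1$. The coefficient of $z_1$ then has valuation $A+2\kappa+3$. By (11), for $j\ge2$ the valuation of the coefficient of $z_1^j$ exceeds this by at least
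$$(j-1)(\kappa+1)-\kappa\ge j-1.$$
So $G$ maps $\mathcal D$ bijectively onto $H_{k-1}+p^{A+2\kappa+3}\mathbb Z_p$, and
$$v(G'(z))=A+\kappa\qquad(z\in\mathcal D).\tag{12}$$

Put $m=\max(A-2,0)$. By (11) and integrality, $v(H_{k-1})\ge m$. Therefore $up^m\in G(\mathcal D)$ for all integers $u$ in some residue class modulo $p^{2\kappa+5}$. Since $p^{2\kappa+5}\le p^5k^2<16p^5E^2$, at least $\delta^{n+1}+1$ values of $u$ in the stated range have this property. They correspond to distinct points $z\in\mathcal D$.

Let $\theta$ be the variable that records the coefficient of $T^{k-1}$ in $H$:

- if $H$ is an entry of $\hat y$, take the corresponding entry of $Y_{k-1}$;
- if $H$ is an entry of $\hat w$, let $\ell$ be its column and take the corresponding entry of $W_{k-1}$;
- if $H=a_r+p^eT$, then $i=k=1$, and we take $\theta=x_r$.

In the first and third cases put $\ell=1$.

**Step 4: (P1) and (P2).** Let $\hat x(T)\in\mathcal O^n$ consist of $a_{<r}$, of $a_r+p^eT$, and of the entries of $\hat y$ for $x_{r+1},\dots,x_n$. Define a ring homomorphism
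$$\rho:\mathbb Q[x,1/P]\to\mathbb Q_p[[T]],\qquad \rho(h)=\sum_j\frac{p^{ej}(\xi^jh)(a)}{j!}T^j.$$
It kills $g_{r+1},\dots,g_n$ and carries $p^e\xi$ to $d/dT$. By (5) and uniqueness, $\rho(\phi)=\hat y$. Hence $\rho(h)=h(\hat x(T))$ for all $h$, and $\rho(\psi)=\hat w\mathbf e_\ell$.

The arc $\hat x$ therefore lies in the variety defined by $x_{<r}=a_{<r}$ and $g_{r+1}=\dots=g_n=0$. Since $J(a)\ne0$, this variety has a unique component through $a$, which is a curve of degree at most $\delta^n$. The Zariski closure of the arc is irreducible and contains $a$, so the arc lies on this curve.

As $P(a)\ne0$, the polynomial $P$ has at most $\delta^{n+1}$ zeros on the curve. The map $z\mapsto\hat x(z)$ is injective. By Step 3 we can thus choose $u$ in the stated range and $z_0\in\mathcal D$ with
$$G(z_0)=up^m,\qquad P(a^+)\ne0,\qquad\text{where }a^+=\hat x(z_0).$$

For $z\in p\mathbb Z_p$, let $\pi(z)\in\mathbb Z_p^{M^+}$ be the assignment
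$$x_r=a_r+p^ez,\qquad Y(T)\equiv\hat y(z+T),\qquad W(T)\equiv\hat w(z+T)\mathbf e_\ell\pmod{T^k}.$$
The formal identities for $\rho$ may be evaluated at $z_0$ after clearing powers of $P$. They give
$$\phi^+(a^+)=\pi(z_0),\qquad p^e(\xi\phi^+_\theta)(a^+)=G'(z_0)\ne0.$$
The first identity proves (P2) and $g_r(a^+)=0$. The other $g_i$ vanish along the whole arc, and $Q^+(a^+)\ne0$. A column operation gives $J^+=J\cdot\xi g_r$. At $a^+$ this equals $J\,Q^+\,\xi\phi^+_\theta$, which is nonzero. This proves (P1).

**Step 5: (P3).** Linearize (6)–(8) at $\pi(z_0)$, and prescribe an integral right-hand side $(\eta_1,\eta_2,\eta_3)$. We must find a solution of valuation at least $-8E$.

First set $\dot x_r=0$. The linearizations of (6) and (7) read
$$\Gamma\dot Y=\eta_1,\qquad \Gamma\dot W+\Gamma_1\dot Y=\eta_2.$$
Here $\Gamma$ and $\Gamma_1$ are matrices over $\mathbb Z_p[T]/(T^k)$, and $\Gamma\,\hat w(z_0+T)=p^EI$. These equations therefore have a solution of valuation at least $-2E$.

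The point $\pi(z)$ satisfies (6) and (7) for every $z$. So the integral vector $\pi'(z_0)$ lies in the kernel of their linearizations. Its $\theta$-entry is $G'(z_0)$. Adding a suitable multiple of $\pi'(z_0)$ achieves $\dot\theta=\eta_3$. By (12), the resulting solution has valuation at least $-(2E+A+\kappa)$.

Finally, $A<4E$ and $\kappa\le\log_2(4E)\le2E$. So the square matrix $F^+_{y^+}$ is invertible at this point, and $p^{8E}$ times its inverse is integral. ∎

### 3.4 Iteration

Starting from the initial system, apply Proposition 3.2 $n$ times, with $E_j=8^jN$.

The numbers of variables satisfy $M_0\le s+(d+1)^n$ and $M_{j+1}\le9E_jM_j$. So one moderate number $K$ bounds $n$, $p$ and all the $E_j$ and $M_j$. The number $K$ does not depend on the degrees that arise along the way.

Let $\sigma_j\ge1$ bound both the degrees and the logarithms of the $\ell^1$-norms of the polynomials $F,Q,g_i,Q\phi$ after $j$ steps. One step forms determinants of order at most $K$, applies (9) fewer than $4K$ times, and introduces constants of bit length at most $K^{O(1)}\sigma_j$. The $\ell^1$-norm is submultiplicative, and a partial derivative multiplies it by at most the degree. Hence
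$$\sigma_{j+1}\le K^{O(1)}\sigma_j.$$
So every $\sigma_j$ is moderate, as are all the labels. Since the initial equations are retained at every step, we obtain the following.

**Corollary 3.3.** *Suppose $f\equiv0\pmod{p^N}$ is solvable. Then some sequence of $n$ labels, of total length $S^{O(1)}$ bits, produces polynomials $g_1,\dots,g_n\in\mathbb Z[x]$ of moderate degree and coefficient length with the following property. They have a common zero $a\in\mathbb Z_p^n$ at which their Jacobian determinant is nonzero and $f(a)\equiv0\pmod{p^N}$.*

## 4. Proof of Theorem C

Call a map *space-efficient* if its input and output have moderate length and it is computable in work space $S^{O(1)}$. We use two standard facts.

First, a composition of $S^{O(1)}$ such maps, with a common moderate bound on the lengths of the intermediate results, is space-efficient. One recomputes each intermediate bit when it is needed.

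Second, integer division, iterated sums and products of integers or integer matrices, and determinants are computable in polylogarithmic space [Bo, BCP]. The same then holds for rational matrix inversion, with fractions left unreduced. A polynomial of moderate degree in $O(n)$ variables has moderately many coefficients. So, by Kronecker substitution, iterated products and determinants involving such polynomials are space-efficient.

In particular, a successor can be computed space-efficiently from a system and a label. Formula (9) is linear in $U$, so computing the numerators of $\xi^j\phi$ and $\xi^j\psi$ is an iterated matrix product. By §3.4, the polynomials $g_1,\dots,g_n$ can be computed space-efficiently from the labels.

It remains to recover the digits of $a$. We first reduce to one variable, by Canny's generalized characteristic polynomial [Ca2].

**Lemma 4.1.** *From $g_1,\dots,g_n$ one can space-efficiently compute nonzero $R_1,\dots,R_n\in\mathbb Z[U]$ such that $R_i(a_i)=0$ for every zero $a\in\mathbb Q_p^n$ of $g$ with nonzero Jacobian determinant.*

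*Proof.* Take a moderate $\delta>\max\deg g_j$ and an indeterminate $t$. Call a monomial reduced if all its exponents are less than $\delta$.

Consider the following $\mathbb Z[t]$-linear operator on polynomials of degree at most $n\delta$ in $x$. It fixes reduced monomials, and in every other monomial it replaces one factor $x_j^\delta$ by $tg_j$. A replacement lowers the degree in $x$, so the $n\delta$-th power of this operator has reduced output. This yields a matrix $A_i(t)$ expressing multiplication by $x_i$ on the reduced monomials, modulo the relations $x_j^\delta=tg_j$. Let $R_i(U)$ be the leading coefficient, with respect to $t$, of $\det(UI-A_i(t))$.

By the implicit function theorem, $a$ extends to a solution $a(\varepsilon)\in\mathbb Q_p[[\varepsilon]]^n$ of the equations $g_j=\varepsilon x_j^\delta$. The values of the reduced monomials at $a(\varepsilon)$ form a nonzero eigenvector of $A_i(1/\varepsilon)$, with eigenvalue $a_i(\varepsilon)$. So $\det(a_i(\varepsilon)I-A_i(1/\varepsilon))=0$. Clear the denominator and set $\varepsilon=0$ to get $R_i(a_i)=0$. ∎

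We now find $p$-adic roots by repeatedly halving a cluster of roots, a strategy familiar from parallel root finding over $\mathbb C$ [Nef].

**Lemma 4.2.** *There is a space-efficient algorithm that takes a nonzero $R\in\mathbb Z[U]$ of moderate degree and coefficient length, together with an advice string of length $S^{O(1)}$, and either aborts or outputs an integer. For every root $\alpha\in\mathbb Z_p$ of $R$, some advice makes the output congruent to $\alpha$ modulo $p^N$.*

*Proof.* Let $R$ have degree $D\ge1$ and coefficients bounded by $2^h$. Let $\beta_1,\dots,\beta_D\in\overline{\mathbb Q}_p$ be its roots, with multiplicity. Then $v(\beta_i)\ge-h$. Put
$$k(e)=\#\{i:v(\beta_i-\alpha)\ge e\}\ge1.$$

We maintain integers $(c,e)$ with $0\le c<p^e$ and $c\equiv\alpha\pmod{p^e}$, starting from $(0,0)$. While $e<N$, let $e'$ be the largest integer in $[e,N]$ with $k(e')>k(e)/2$. One round will replace $e$ by $e'+1$. Each round either halves $k(e)$ or ends the process, so there are at most $1+\log_2D$ rounds.

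The advice for a round includes $e'$ and $k=k(e')$. Two disjoint discs cannot each contain more than half of the $k(e)$ roots. Therefore $v(\beta_i-\alpha)\ge e'$ holds if and only if
$$v(\beta_i-c)\ge e\quad\text{and}\quad\#\{j:v(\beta_i-\beta_j)\ge e'\}=k.\tag{13}$$
We approximate the mean of the $k$ roots satisfying (13).

Put $L=N+2D+h$ and
$$\chi(z)=\frac1{1+(p\,z^{2D^2})^L},\qquad \Lambda(z)=\prod_{0\le j\le D,\ j\ne k}\frac{z-j}{k-j}.$$
Let $z$ have degree at most $D^2$ over $\mathbb Q_p$. If $v(z)\ge0$, then $\chi(z)\equiv1\pmod{p^L}$. Otherwise $v(z)\le-1/D^2$, and $\chi(z)\equiv0\pmod{p^L}$. Thus
$$n_i=\sum_j\chi\big((\beta_i-\beta_j)/p^{e'}\big)$$
is congruent modulo $p^L$ to the count in (13).

The coefficients of $\Lambda$ have valuation at least $-D$, and $v(k)\le D$. It follows that
$$\mu=\frac1k\sum_i\beta_i\,\chi\big((\beta_i-c)/p^e\big)\,\Lambda(n_i)$$
differs from the desired mean by an element of valuation at least $L-2D-h=N$. Hence $v(\mu-\alpha)\ge e'-v(k)$.

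The number $\mu$ is rational and can be computed space-efficiently, as follows. Let $\mathsf C$ be the rational companion matrix of $R$. The matrix
$$\chi\big((\mathsf C\otimes I-I\otimes\mathsf C)/p^{e'}\big)$$
is defined, because $\chi$ has no pole at an eigenvalue. It is a polynomial in $\mathsf C\otimes I$ and $I\otimes\mathsf C$. Its partial trace $\mathsf N$ over the second factor is therefore a polynomial in $\mathsf C$, and this polynomial takes the value $n_i$ at $\beta_i$. So
$$\mu=\frac1k\operatorname{tr}\Big(\mathsf C\,\chi\big((\mathsf C-cI)/p^e\big)\,\Lambda(\mathsf N)\Big).$$

There is an integer $j$ with $0\le j<p^{v(k)+1}\le pD$ such that
$$\alpha\equiv\mu+jp^{e'-v(k)}\pmod{p^{e'+1}}.$$
Include $j$ in the advice, and reduce the right side modulo $p^{e'+1}$ to obtain the new $c$. For this reduction, cancel powers of $p$, invert the denominator modulo $p$ by search, and lift the inverse by a geometric series. If incorrect advice makes the fraction nonintegral, abort.

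Each round is space-efficient, uses $O(\log(pDN))$ bits of advice, and returns a state of moderate length. There are $O(\log D)$ rounds, which proves the lemma. ∎

*Proof of Theorem C.* Enumerate all label sequences within the bounds of Section 3, together with all $n$-tuples of advice strings. This takes space $S^{O(1)}$. For each choice:

1. compute $g_1,\dots,g_n$;
2. compute $R_1,\dots,R_n$ by Lemma 4.1;
3. compute integers $c_1,\dots,c_n$ by Lemma 4.2;
4. test whether $f(c_1,\dots,c_n)\equiv0\pmod{p^N}$.

Skip the choices for which a step is undefined. The whole computation is space-efficient.

If a test succeeds, we recompute the $c_i$ and output them as a solution. Conversely, if the congruence is solvable, take the labels and the point $a$ from Corollary 3.3. By Lemmas 4.1 and 4.2, some advice gives $c_i\equiv a_i\pmod{p^N}$ for all $i$, and that test succeeds. ∎

## 5. Scope

The theorems concern compact domains. They do not cover inequations $g\ne0$ with no upper bound on $v(g)$, or equivalently affine systems over $\mathbb Q_p$ with unbounded variables. By Theorem A and rescaling, that problem would also lie in PSPACE if every solvable system had a solution with $v(x)\ge-\tau d^{n^{O(1)}}$. I have not proved such a bound.

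Solvability over $\mathbb Z_p$ is NP-hard, because $x^2=x$ defines $\{0,1\}$. No PSPACE-hardness is claimed.
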